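\documentclass{article}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\renewcommand{\SS}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Fin}{\mathcal{F}in_\ast}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{On Finite Covers of the Sphere Spectrum, Bialgebras, Torsors and Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
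\maketitle

\begin{abstract}
We study $\E_\infty$-rings whose underlying spectrum is finite, which we regard as the finite covers of the sphere spectrum $\SS$, and we determine which number fields are their generic fibers. A field $K$ occurs if and only if each completion of $K$ at a finite place contains a copy of the completion at some unramified place over the same prime. In that case an order of $K$ lifts to an $\E_\infty$-ring which is a free $\SS$-module. Thus every cubic field without a totally ramified prime occurs. So does the algebra $\Q\times L$, for every number field $L$. The lifts are cut out of the dual of a cocommutative bialgebra by James--Hopf maps. The converse follows from a Nullstellensatz for finite covers, for which we also prove a Hasse principle. We deduce that every nonzero finite cover satisfies effective descent, and that every Galois extension of $\SS$ with stably dualizable Galois group is trivial, extending Rognes' theorem for finite groups.
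\end{abstract}

\tableofcontents

\subsection*{Acknowledgements:}
Several of the ideas used below belong to others. The Frobenius of an $\E_\infty$-ring is due to Nikolaus and Scholze \cite{NS}. Its use as an endomorphism of a finite ring, in combination with Mandell's theory of cochains, goes back to Nikolaus and to Yuan \cite{Yuan}. Carmeli \cite{Car} combined it with the arithmetic square to compute the strict Picard spectrum of $\SS$. The construction of Section \ref{sec:coalg} is a deformation of the classical fibrations of James and Toda \cite{James,Toda}.

\section{Introduction}

In \cite{Bea}, Beardsley sets up bialgebras, comodules and descent data in $\infty$-categories in order to view a Thom spectrum as a torsor over its ground ring. Behind this, and behind the Galois theory of Rognes \cite{Rog} which motivates it, is the question of what covers and torsors the sphere spectrum has. We take up that question for covers which are finite and commutative.

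The known results are mostly negative. Rognes showed that $\SS$ has no nontrivial Galois extension with finite Galois group \cite[Theorem 10.3.3]{Rog}. Schw\"anzl, Vogt and Waldhausen showed that $\Z[i]$ has no $\E_\infty$-lift to $\SS$ \cite{SVW}, and Devalapurkar found related obstructions to adjoining roots of unity at every chromatic height \cite{Dev}. The standard examples of finite $\E_\infty$-rings are cochains on finite complexes, monoid rings and square-zero extensions. The number fields which appear in their homotopy are all cyclotomic. We show that the obstruction is stronger than these results indicate, and also that it is the only one: once it vanishes, arbitrary ramification can be realized.

Section \ref{sec:points} contains the obstruction. Let $R$ be a finite $\E_\infty$-ring and let $\kappa$ be a finite field. We prove that every homomorphism $\pi_0R\to\kappa$ is the reduction of a map of $\E_\infty$-rings
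\[R\to\SS_\kappa\]
into the spherical Witt vectors (Theorem \ref{thm:local}). We then prove a Hasse principle: a homomorphism $\pi_0R\to\Z$ comes from a map $R\to\SS$ as soon as it comes from a map $R\to\SS_p$ for every prime $p$ (Theorem \ref{thm:hasse}).

Section \ref{sec:coalg} contains the construction. Let $E=W(\kappa)[1/p]$. For every finite \'etale $E$-algebra $L$, however wildly ramified, we build a finite free $\SS_\kappa$-algebra with generic fiber $E\times L$ (Theorem \ref{thm:localexistence}). We start from the tensor algebra on a primitive generator. This is an $(\infty,1)$-bialgebra in the sense of \cite{Bea}, and its dual lifts a divided power algebra. The James--Hopf maps make sense for coalgebras. They provide enough endomorphisms of the dual to impose an arbitrary polynomial relation on its generator, after rescaling by a power of $p$.

Our first application, in Section \ref{sec:torsors}, is to descent and torsors. The unit of every nonzero finite $\E_\infty$-ring splits as a map of spectra, so every finite cover of $\SS$ satisfies effective descent (Corollary \ref{cor:split}). Moreover every $G$-Galois extension of $\SS$ is trivial, for all of the topological groups $G$ admitted in \cite{Rog}, and in particular for all compact Lie groups (Theorem \ref{thm:galois}).

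Our second application, in Section \ref{sec:fields}, is the main result of the paper (Theorem \ref{thm:main}). A finite \'etale $\Q$-algebra $K$ is the generic fiber of a finite $\E_\infty$-ring if and only if, for every prime $p$,
\[\text{\emph{each field factor of $K\otimes\Q_p$ contains a copy of an unramified one.}}\]
When this holds, the ring can be taken to be a free $\SS$-module. No Galois extension of $\Q$ other than $\Q$ qualifies. On the other hand, there is an $\E_\infty$-structure on $\SS\oplus\SS\oplus\SS$ whose ring of components is an order in the cubic field of discriminant $-23$.

The local theorem is a short step from \cite{Man,DAG,Yuan}, and some experts may have noticed it. It is an analogue, for finite algebras over the sphere, of the chromatic Nullstellensatz \cite{BSY}. The condition on $K$ resembles the local condition in Borger and de Smit's study of integral models of $\Lambda$-rings \cite{BdS}. For other recent work on maps between spherical lifts and on Galois extensions, see \cite{CNY} and \cite{Kei}. We do not know of an earlier source for the Hasse principle, for the construction, or for the classification.

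Our results have two limits. We classify generic fibers, and we do not decide which individual orders lift. We also say nothing about infinite covers such as $\SS\to MU$, for which Theorem \ref{thm:local} is false.

Finally, Appendix \ref{app} proves the statement about rational algebras which is needed for the Hasse principle.

\section{Background}\label{sec:background}

We use the language of \cite{HA}. The word \emph{ring} means $\E_\infty$-ring, and discrete commutative rings are identified with their Eilenberg--MacLane spectra. We write $\Map$ for spaces of ring maps, $\Hom$ for sets of homomorphisms of discrete rings, and $L_R$ for the cotangent complex.

\begin{defi}
A ring $R$ is \emph{finite} if its underlying spectrum is finite. It is \emph{finite free} if that spectrum is a finite sum of copies of $\SS$. Its \emph{generic fiber} is $\pi_0R\otimes\Q$. An algebra over the $p$-complete sphere $\SS_p$ is \emph{$p$-finite} if it is perfect as an $\SS_p$-module.
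\end{defi}

For a finite field $\kappa$ of characteristic $p$, let $\SS_\kappa$ be the \'etale $\SS_p$-algebra with $\pi_0\SS_\kappa=W(\kappa)$ \cite[7.5.0.6]{HA}. It is a finite free $\SS_p$-module, and $\F_p\otimes\SS_\kappa\simeq\kappa$. The positive stable stems are finite, so the rationalization of $\prod_p\SS_p$ is the discrete ring $\Af=\Q\otimes\prod_p\Z_p$ of finite adeles. The arithmetic square is therefore an equivalence of rings
\begin{equation}\label{eq:fracture}
\SS\simeq\Q\times_{\Af}\textstyle\prod_p\SS_p.
\end{equation}

Every ring $R$ has two natural ring maps $R\to R^{tC_p}$ to its Tate construction for the trivial action. These are the canonical map $\mathrm{can}$ and the Frobenius $\phi_R$ \cite[\S IV.1]{NS}. By the theorems of Lin and Gunawardena \cite{Lin,Gun}, $\mathrm{can}$ is an equivalence for $\SS_p$. By exactness it is an equivalence for every $p$-finite ring.

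\begin{defi}
For a $p$-finite ring $R$, we write $\varphi$ for the ring endomorphism $\mathrm{can}^{-1}\circ\phi_R$ of $R$.
\end{defi}

If $A$ is an $\F_p$-algebra, then $\phi_A$ induces the total power operation on homotopy groups. This takes values in series with coefficients in $\pi_\ast A$ and monomials in $\pi_\ast\F_p^{tC_p}$. The coefficient of the monomial $1$ is the degree-preserving power operation $P^0$, up to a unit depending only on the degree. On $\pi_0A$ it is the $p$th power map.

The following is Lurie's form of Mandell's theorem \cite{Man}. It combines the description of the cochain algebras of $p$-profinite spaces as the solvable algebras \cite[Theorem 3.5.8]{DAG} with the full faithfulness of cochains \cite[\S3.1]{DAG} and the vanishing of their cotangent complexes \cite[\S2.4]{DAG}. Solvability follows from the hypothesis below by Lang's theorem.

\begin{thm}[Mandell, Lurie]\label{thm:ML}
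Let $k=\overline{\F}_p$, and let $A$ be a $k$-algebra whose homotopy groups are finite dimensional and acted on bijectively by $P^0$. Then $A$ is the ring of $k$-valued cochains on a $p$-profinite space. In particular $L_{A/k}\simeq0$, and the map $\pi_0\Map_k(A,k)\to\Hom_k(\pi_0A,k)$ is a bijection.
\end{thm}

Our coalgebras are $\E_\infty$-coalgebras, defined as in \cite[\S3]{Bea} to be algebras in the opposite category. Let $S$ be a ring. Colimits of coalgebras in $Mod_S$ are computed on underlying modules, and the tensor product is the cartesian product of coalgebras; these statements are dual to \cite[3.2.2.5, 3.2.4.7]{HA}. So products of coalgebras preserve colimits in each variable. The $S$-linear dual $C^\vee$ of a coalgebra is an $S$-algebra. On dualizable objects, $C\mapsto C^\vee$ is an anti-equivalence between coalgebras and algebras.

\section{Points of Finite Rings}\label{sec:points}

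\subsection{Local Points}

\begin{lem}\label{lem:lift}
Let $D$ be a ring with $\F_p\otimes L_D\simeq0$, and let $C$ be a $p$-finite ring. Then $\Map(D,C)\to\Map(D,\F_p\otimes C)$ is an equivalence.
\end{lem}

\begin{proof}
The maps $\Z/p^{n+1}\to\Z/p^n$ and $\tau_{\le n+1}\SS_p\to\tau_{\le n}\SS_p$ are square-zero extensions \cite[\S7.4.1]{HA}. Their fibers have finite filtrations whose layers are shifts of $\F_p$. Tensoring with $C$ over $\SS_p$ preserves square-zero extensions, and it preserves limits because $C$ is dualizable. So $C\to\F_p\otimes C$ is built, by composition and limits of towers, from square-zero extensions $C'\to C''$ whose fibers $N$ are finite extensions of shifts of $\F_p\otimes C$.

Given a map $D\to C''$, the layers of $N$ become modules over $\F_p\otimes D$. Hence all $D$-module maps from $L_D$ to shifts of $N$ vanish, and the space of lifts to $C'$ is contractible.
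\end{proof}

\begin{lem}\label{lem:hurewicz}
Let $R$ be $p$-finite and let $\kappa$ be a finite field of characteristic $p$. The Hurewicz map induces a bijection
\[\Hom(H_0(R;\F_p),\kappa)\to\Hom(\pi_0R,\kappa).\]
\end{lem}

\begin{proof}
Both $\pi_0R$ and $H_0(R;\F_p)$ are finite $\Z_p$-algebras. Choose a finite extension $\kappa'$ of $\kappa$ into which all of their residue fields embed. If $O$ is either algebra, homomorphisms $O\to\kappa'$ correspond to primitive idempotents of $O\otimes_{\Z_p}W(\kappa')$.

Idempotents are corepresented by the \'etale algebra $\SS\times\SS$. So Lemma \ref{lem:lift}, applied to $D=\SS\times\SS$ and $C=R\otimes_{\SS_p}\SS_{\kappa'}$, shows that the two sets of idempotents agree. This proves the lemma for $\kappa'$. Now pass to $\mathrm{Gal}(\kappa'/\kappa)$-invariants.
\end{proof}

\begin{lem}\label{lem:P0}
Let $R$ be $p$-finite. In each degree, the endomorphism of $H_\ast(R;\F_p)$ induced by $\varphi$ is a unit multiple of $P^0$. In degree zero it is the $p$th power map.
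\end{lem}

\begin{proof}
Put $A=\F_p\otimes R$. Since $R$ is perfect over $\SS_p$, the canonical map of $R$ gives an equivalence $\F_p^{tC_p}\otimes R\simeq A^{tC_p}$. The ring $A$ is the coproduct of $\F_p$ and $R$, and the Frobenius is natural. So under this equivalence $\phi_A=\phi_{\F_p}\otimes\varphi$.

Let $c\colon\F_p^{tC_p}\to\F_p$ be the map which extracts the coefficient of $1$; it is linear for the canonical $\F_p$-module structure. Then $c\circ\phi_{\F_p}$ is an endomorphism of the spectrum $\F_p$ which is the identity on $\pi_0$, so it is the identity. Therefore $(c\otimes R)\circ\phi_A\simeq\F_p\otimes\varphi$. On homotopy groups, the left-hand side is the operation recalled in Section \ref{sec:background}.
\end{proof}

\begin{thm}[Nullstellensatz]\label{thm:local}
Let $R$ be a finite or $p$-finite ring, and let $\kappa$ be a finite field of characteristic $p$. For every homomorphism $\bar\epsilon\colon\pi_0R\to\kappa$ there is a ring map $R\to\SS_\kappa$ such that the composite $\pi_0R\to W(\kappa)\to\kappa$ is $\bar\epsilon$.
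\end{thm}

\begin{proof}
After tensoring with $\SS_p$ we may assume that $R$ is $p$-finite. Let
\[B=\mathrm{colim}\,(R\overset{\varphi}\to R\overset{\varphi}\to R\to\cdots).\]
By Lemma \ref{lem:P0}, $H_\ast(B;\F_p)$ is finite dimensional, $P^0$ acts bijectively on it, and $H_0(B;\F_p)$ is the perfection of $H_0(R;\F_p)$. By Lemma \ref{lem:hurewicz} and the perfectness of $\kappa$, the homomorphism $\bar\epsilon$ extends to $H_0(B;\F_p)$.

Apply Theorem \ref{thm:ML} to $k\otimes B$, where $k=\overline\F_p\supset\kappa$. The components of $\Map(B,k)$ correspond to the homomorphisms $H_0(B;\F_p)\to k$. The component belonging to $\bar\epsilon$ is therefore preserved by the automorphism $\sigma(a)=a^{|\kappa|}$ of $k$. Since $\sigma-1$ is surjective, $\kappa$ is the homotopy equalizer of $\sigma$ and the identity. So a point $g$ of this component, together with a path from $g$ to $\sigma g$, is a ring map $B\to\kappa$ inducing $\bar\epsilon$.

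Theorem \ref{thm:ML} also gives $k\otimes L_B\simeq L_{k\otimes B/k}\simeq0$, so $\F_p\otimes L_B\simeq0$. By Lemma \ref{lem:lift}, the map $B\to\kappa$ lifts to $\SS_\kappa$. Restrict the lift to $R$.
\end{proof}

\begin{rem}
Full commutativity is essential. For odd $p$ the Moore spectrum $\SS/p^{n+1}$ is an $\E_n$-ring \cite{Bur}, and it has no unital map to any $\SS_\kappa$.
\end{rem}

\subsection{Global Points}

\begin{thm}[Hasse principle]\label{thm:hasse}
Let $R$ be a finite ring and let $\epsilon\colon\pi_0R\to\Z$ be a homomorphism. Then $\epsilon$ is induced by a ring map $R\to\SS$ if and only if, for every prime $p$, the composite $\pi_0R\to\Z\to\Z_p$ is induced by a ring map $R\to\SS_p$.
\end{thm}

\begin{proof}
Necessity is clear. Conversely, suppose given maps $f_p\colon R\to\SS_p$ inducing $\epsilon$. Any one of them gives a map $R\otimes\Q\to\Q_p$ inducing $\epsilon$, so Proposition \ref{prop:rational} applies to $R\otimes\Q$. It provides a map $f_0\colon R\to\Q$ inducing $\epsilon$. Since $\Af$ is reduced, it also provides a homotopy between the two composites
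\[R\overset{f_0}\longrightarrow\Q\to\Af\qquad\text{and}\qquad R\overset{(f_p)}\longrightarrow\textstyle\prod_p\SS_p\to\Af.\]
By \eqref{eq:fracture}, these data determine a map $R\to\SS$, and it induces $\epsilon$.
\end{proof}

\section{Coalgebra}\label{sec:coalg}

In this section we fix a finite field $\kappa$ of characteristic $p$. We write $S=\SS_\kappa$, $W=W(\kappa)$ and $E=W[1/p]$. Let $\X$ be the $\infty$-category of coalgebras in $Mod_S$. Its terminal object is $S$, so a pointed object of $\X$ is a coaugmented coalgebra.

\subsection{The James Bialgebra}

We first explain how to apply a natural construction on finite pointed sets to a pointed coalgebra. Write $\Fin$ for the category of finite pointed sets and $\mathcal{S}$ for the $\infty$-category of spaces.

\begin{defi}\label{def:eval}
Let $Y$ be a pointed object of $\X$. The pointed powers of $Y$ form a functor $\Fin^{op}\to\X$, given by $\langle n\rangle\mapsto Y^n$, which preserves finite products. We denote its colimit-preserving extension along the Yoneda embedding by
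\[Fun(\Fin,\mathcal{S})\to\X,\qquad F\mapsto F(Y).\]
\end{defi}

\begin{rem}\label{rem:eval}
The construction is functorial in $Y$. It preserves finite products in $F$, because it does so on representable functors and products preserve colimits in each variable on both sides. For $G\colon\Fin\to\Fin$ there is a natural equivalence $(F\circ G)(Y)\simeq F(G(Y))$. Indeed, both sides preserve colimits in $F$, and on the functor represented by $\langle n\rangle$ both are $G(Y)^n$. The same remarks apply to coalgebras in graded $S$-modules, compatibly with forgetting the grading.
\end{rem}

For a finite pointed set $A$, let $J(A)$ be the free monoid on $A$ with the base point as unit. Let $J_m(A)$ be the set of words of length at most $m$. The James--Hopf maps
\[H_n\colon J(A)\to J(A^{\wedge n}),\qquad a_1\cdots a_m\mapsto\prod_{i_1<\cdots<i_n}a_{i_1}\wedge\cdots\wedge a_{i_n},\]
with the product taken in lexicographic order, are natural in $A$ \cite{James}. The map $H_n$ is constant on $J_{n-1}(A)$. On $J_n(A)$ it is the collapse onto $A^{\wedge n}\subset J(A^{\wedge n})$.

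Definition \ref{def:eval} now gives coalgebras $Y^{\wedge n}$, $J_m(Y)$ and $J(Y)$, and coalgebra maps $H_n\colon J(Y)\to J(Y^{\wedge n})$. The object $J(Y)$ is a monoid in $\X$, which is to say an $(\infty,1)$-bialgebra in the terminology of \cite[\S3.1]{Bea}.

\begin{lem}\label{lem:james}
Let $Y$ have underlying pointed module $S\oplus V$. Then $Y^{\wedge n}\simeq S\oplus V^{\otimes n}$, and the multiplication of $J(Y)$ induces equivalences of modules
\[\bigoplus_{n\le m}V^{\otimes n}\simeq J_m(Y)\qquad\text{and}\qquad\bigoplus_{n\ge0}V^{\otimes n}\simeq J(Y).\]
\end{lem}

\begin{proof}
The pointed set $A^{\wedge n}$ is the total homotopy cofiber of the $n$-fold product of the map $\ast\to A$. It is also the homotopy cofiber of the injection $J_{n-1}(A)\to J_n(A)$, compatibly with the product map $A^n\to J_n(A)$. These colimits are preserved by evaluation at $Y$ and by passage to underlying modules. The first description computes $Y^{\wedge n}$. The second shows that $V^{\otimes n}\to Y^{\otimes n}\to J_n(Y)$ maps by an equivalence to the cofiber of $J_{n-1}(Y)\to J_n(Y)$. The lemma follows by induction and passage to the colimit.
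\end{proof}

\begin{defi}
Let $X=S\oplus Sy$ be the pointed coalgebra dual to the trivial square-zero extension of $S$ by $S$. We put $\Gamma=J(X)^\vee$ and $\Gamma_{<j}=J_{j-1}(X)^\vee$. These are augmented $S$-algebras.
\end{defi}

By Lemma \ref{lem:james}, $J(X)$ is a free $S$-module, and $\pi_0J(X)$ is the bialgebra $W[y]$ with $y$ primitive. Let $\gamma_n$ be dual to $y^n$, and put $x=\gamma_1$. Then
\[\pi_0\Gamma=\prod_{n\ge0}W\gamma_n\subset E[[x]],\qquad\gamma_n=x^n/n!.\]
Each $\pi_iS$ is finitely presented over $W$, so $\pi_\ast\Gamma=\pi_0\Gamma\otimes_W\pi_\ast S$. The algebra $\Gamma_{<j}$ is the free $S$-module on $\gamma_0,\dots,\gamma_{j-1}$.

\begin{lem}\label{lem:scale}
For every $n\ge1$ and $c\in W$ there is a map of pointed coalgebras $X^{\wedge n}\to X$ which sends $y^{\otimes n}$ to $cy$.
\end{lem}

\begin{proof}
Lift $X$ to graded modules by giving $y$ weight one. The augmentation ideal of $(X^{\wedge n})^\vee$ is then a copy of $S$ in the single weight $-n$.

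An augmented graded algebra of this form is a trivial square-zero extension. To see this, note that deleting the weights below $-n$ is a monoidal localization of the nonpositively graded modules. The algebra is equivalent to the localization of the free algebra on its augmentation ideal, and so is the trivial square-zero extension.

Now forget the grading. Both $X^\vee$ and $(X^{\wedge n})^\vee$ are trivial square-zero extensions by $S$. Multiplication by $c$ on $S$ induces a map of augmented algebras between them, and we take its dual.
\end{proof}

\begin{prop}\label{prop:endo}
Let $1\le j\le q$, and let $f=\sum_{n=j}^qc_n\gamma_n$ with $c_n\in W$. There is an $S$-algebra map $\Phi\colon\Gamma\to\Gamma$ which is given on $\pi_0$ by
\[\Phi\Big(\sum_na_n\gamma_n\Big)=\sum_na_n\frac{f^n}{n!},\]
and whose composite with $\Gamma\to\Gamma_{<j}$ factors through the augmentation $\Gamma\to S$.
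\end{prop}

\begin{proof}
Let $\lambda_n$ be the map of coalgebras
\[J(X)\overset{H_n}\longrightarrow J(X^{\wedge n})\longrightarrow J(X),\]
where the second map is induced by Lemma \ref{lem:scale} with $c=c_n$. Let $\lambda$ be the product $\lambda_j\lambda_{j+1}\cdots\lambda_q$, formed using the monoid structure of the target, and let $\Phi$ be the dual of $\lambda$. Each factor is constant on $J_{j-1}(X)$, and hence so is $\lambda$. This proves the last assertion.

We compute $\lambda_n^\ast x$. The map $J(X^{\wedge n})\to J(X)$ is multiplicative, so it pulls $x$ back to $c_n$ times the coefficient of the generator $y^{\otimes n}$. This functional is supported in weight $n$. The map $H_n$ preserves weights and sends $y^n$ to that generator. Therefore $\lambda_n^\ast x=c_n\gamma_n$.

Let $\varepsilon$ be the counit of $W[y]$. The functional $x$ satisfies $x(ab)=x(a)\varepsilon(b)+\varepsilon(a)x(b)$, so pulling it back turns products of coalgebra maps into sums. Thus $\Phi(x)=f$. As $\pi_0\Gamma$ is torsion free, it follows that $\Phi(\gamma_n)=f^n/n!$. Finally, $\Phi$ is dual to a map of free modules, so it is continuous for the product topology. This gives the formula.
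\end{proof}

\subsection{Finite Quotients}

\begin{prop}\label{prop:free}
In Proposition \ref{prop:endo}, suppose that $q$ is a power of $p$, that $c_q=1$, and that $c_n\in p^2W$ for $n<q$. Then $\Phi$ makes $\Gamma$ into a free $\Gamma$-module on $\gamma_0,\dots,\gamma_{q-1}$. The pushout
\[Q=\Gamma\otimes_{\Phi,\Gamma}S\]
is a free $S$-module on the same elements, and $\pi_0Q[1/p]\cong E[x]/(f)$.
\end{prop}

\begin{proof}
We have $\gamma_q^n/n!=u_n\gamma_{nq}$, where $u_n=(nq)!/(n!\,(q!)^n)$. By Legendre's formula, $u_n$ is a $p$-adic unit. Write $f=\gamma_q+p^2h$ with $h\in\pi_0\Gamma$. Since $p^{2i}/i!\in p\Z_p$ for $i\geq1$, we get
\[\Phi(\gamma_n)=\sum_{i=0}^nu_{n-i}\gamma_{(n-i)q}\,\frac{p^{2i}}{i!}\,h^i\equiv u_n\gamma_{nq}\pmod p.\]
For $0\le i<q$ we have $\gamma_i\gamma_{nq}=\binom{i+nq}{i}\gamma_{i+nq}$, and this binomial coefficient is a unit by Lucas' theorem. Hence the map
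\[(\pi_0\Gamma)^{q}\to\pi_0\Gamma,\qquad(a_0,\dots,a_{q-1})\mapsto\sum_i\gamma_i\Phi(a_i)\]
is bijective modulo $p$. Its source and target are $p$-complete and torsion free, so it is bijective. Because $\pi_\ast\Gamma=\pi_0\Gamma\otimes_W\pi_\ast S$, the corresponding map of $\Gamma$-modules is an equivalence.

By base change, $Q$ is free on $\gamma_0,\dots,\gamma_{q-1}$. So $\pi_0Q[1/p]$ has basis $1,x,\dots,x^{q-1}$ over $E$. The polynomial $f=\Phi(x)$ has degree $q$ and vanishes in $\pi_0Q$, since $x$ lies in the augmentation ideal. This identifies $\pi_0Q[1/p]$.
\end{proof}

\begin{rem}
When $f=\gamma_q$, the algebra $Q$ is $\Gamma_{<q}$. In this case Proposition \ref{prop:free} is the analogue for coalgebras of the $p$-local fibration $J_{q-1}S^{2n}\to\Omega S^{2n+1}\to\Omega S^{2nq+1}$. Among spheres, the James--Hopf maps for different $n$ have targets of different dimensions. Lemma \ref{lem:scale} gives them a common target, so that they can be multiplied together.
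\end{rem}

\begin{thm}\label{thm:localexistence}
For every finite \'etale $E$-algebra $L$ there is an $S$-algebra $P$ which is a finite free $S$-module and satisfies $\pi_0P[1/p]\cong E\times L$.
\end{thm}

\begin{proof}
If $L=0$, take $P=S$. Otherwise let $d=\dim_EL$. Since $E$ is infinite, $L$ is generated over $E$ by a unit $\theta$. So $L\cong E[x]/(g)$, where $g$ is the characteristic polynomial of $\theta$ and $g(0)\neq0$.

Choose a power $q>d$ of $p$, and put $j=q-d$ and
\[f=x^jg(x)/q!=\sum_{n=j}^qc_n\gamma_n,\]
so that $c_q=1$. Replacing $\theta$ by $p^N\theta$ multiplies $c_n$ by $p^{N(q-n)}$. We may therefore assume that $c_n\in p^2W$ for $n<q$. Proposition \ref{prop:free} gives a finite free $S$-algebra $Q$ with
\[\pi_0Q[1/p]\cong E[x]/(x^j)\times L.\]

It remains to shrink the first factor. By Proposition \ref{prop:endo}, the map $\Gamma\to\Gamma_{<j}$ extends over the pushout $Q$. The resulting map $Q\to\Gamma_{<j}$ sends the basis element $\gamma_i$ to $\gamma_i$ if $i<j$, and to zero otherwise. So its fiber is a free $S$-module of rank $d$. After inverting $p$, it is the projection onto $E[x]/(x^j)$. The pullback
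\[P=Q\times_{\Gamma_{<j}}S\]
along the unit of $\Gamma_{<j}$ is therefore free of rank $d+1$, and $\pi_0P[1/p]\cong E\times L$.
\end{proof}

\section{Some Applications}

\subsection{Descent and Torsors}\label{sec:torsors}

\begin{cor}\label{cor:split}
Let $R$ be a nonzero finite ring. Then $R\otimes\Q\neq0$, and the unit $\SS\to R$ admits a retraction as a map of spectra. In particular $\SS\to R$ satisfies effective descent.
\end{cor}

\begin{proof}
The ring $\pi_0R$ is a nonzero finite $\Z$-algebra, so it maps to some finite field $\kappa$. By Theorem \ref{thm:local} it maps to $W(\kappa)$, and hence it has positive rank. It follows that $\pi_0R$ maps to a finite field of every characteristic $p$. Applying Theorem \ref{thm:local} again gives, for every $p$, a ring map from $R$ to some $\SS_\kappa$. The unit $\SS_p\to\SS_\kappa$ has a retraction as a map of spectra.

Let $\iota\colon I\to\SS$ be the fiber of the unit of $R$. We have shown that $\iota$ vanishes in $[I,\SS_p]=[I,\SS]\otimes\Z_p$ for every $p$. The group $[I,\SS]$ is finitely generated, so $\iota=0$ and the unit splits. A ring map with a module retraction satisfies effective descent \cite[\S3.3]{MatG}.
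\end{proof}

\begin{rem}
Together with \cite[\S4.1]{Bea}, this identifies the $\infty$-category of spectra with that of comodules over the descent coring $R\otimes R$, for every nonzero finite ring $R$.
\end{rem}

Let $G$ be a topological group which is \emph{stably dualizable}, meaning that $\Sigma^\infty_+G$ is a finite spectrum. A \emph{$G$-Galois extension} of $\SS$ is a ring $B$ with a $G$-action such that the natural maps $\SS\to B^{hG}$ and $B\otimes B\to F(G_+,B)$ are equivalences \cite[Definition 4.1.3]{Rog}. It is \emph{trivial} if it is equivariantly equivalent to $F(G_+,\SS)$.

\begin{thm}\label{thm:galois}
For every stably dualizable group $G$, every $G$-Galois extension of $\SS$ is trivial.
\end{thm}

\begin{proof}
Let $B$ be such an extension. It is nonzero, and it is finite by \cite[Proposition 6.2.1]{Rog}.

For a finite ring $C$, put $\Sigma(C)=\Hom(\pi_0C,\overline\Q)$. Homogeneous elements of $\pi_\ast C\otimes\Q$ of nonzero degree are nilpotent. So the K\"unneth formula gives $\Sigma(C\otimes C')=\Sigma(C)\times\Sigma(C')$. We also have $\Sigma(F(G_+,\SS))=\pi_0G$. The equivalence $B\otimes B\simeq F(G_+,B)$ therefore says that $\pi_0G$ acts simply transitively on $\Sigma(B)$, which is nonempty by Corollary \ref{cor:split}.

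The action of $\mathrm{Gal}(\overline\Q/\Q)$ on $\Sigma(B)$ commutes with that of $\pi_0G$. So a Galois automorphism which fixes one point fixes them all. For each prime $p$, Theorem \ref{thm:local} gives a homomorphism from $\pi_0B$ to the ring of integers of an unramified extension of $\Q_p$. Thus each inertia group at $p$ fixes a point of $\Sigma(B)$, and so acts trivially. By Minkowski's theorem the whole Galois group acts trivially. Hence every element of $\Sigma(B)$ takes values in $\Z$.

Fix $\epsilon\in\Sigma(B)$. For each $p$, Theorem \ref{thm:local} lifts the reduction of $\epsilon$ modulo $p$ to a ring map $B\to\SS_p$. This map induces some element of $\Sigma(B)$. After precomposing it with the action of a suitable element of $G$, we may assume that it induces $\epsilon$. Theorem \ref{thm:hasse} now gives a ring map $B\to\SS$. Base change of $B\otimes B\simeq F(G_+,B)$ along this map is an equivariant equivalence $B\simeq F(G_+,\SS)$.
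\end{proof}

\subsection{Number Fields}\label{sec:fields}

\begin{thm}\label{thm:main}
Let $K$ be a finite \'etale $\Q$-algebra. The following are equivalent.
\begin{enumerate}
\item There is a finite free ring $R$ such that $\pi_0R$ is an order in $K$.
\item There is a finite ring whose generic fiber, modulo its nilradical, is isomorphic to $K$.
\item For every prime $p$ and every field factor $K_v$ of $K\otimes\Q_p$, there is a field factor $K_w$ of $K\otimes\Q_p$ which is unramified over $\Q_p$ and admits a $\Q_p$-embedding into $K_v$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2).

Suppose that $R$ is as in (2), and let $K_v$ be a field factor of $K\otimes\Q_p$ with residue field $\kappa$. The image of $\pi_0R$ in $K_v$ is integral, so it reduces to a homomorphism $\pi_0R\to\kappa$. By Theorem \ref{thm:local} there is a homomorphism $\pi_0R\to W(\kappa)$. This induces a map of $\Q_p$-algebras
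\[K\otimes\Q_p\to W(\kappa)[1/p]\subset K_v.\]
It factors through a single field factor $K_w$, which is unramified. This proves (3).

Now assume (3), and let $n=\dim_\Q K$. We first construct, for each prime $p$, an $\SS_p$-algebra $R_p$ which is free of rank $n$ and for which $\OO_p=\pi_0R_p$ is an order in $K\otimes\Q_p$. For each ramified factor $K_v$, choose an unramified factor $K_{w(v)}$ and an embedding $K_{w(v)}\to K_v$. For each unramified factor $K_w$, with residue field $\kappa_w$, let
\[L_w=\prod_{w(v)=w}K_v.\]
This is a finite \'etale $K_w$-algebra, possibly zero. Theorem \ref{thm:localexistence} gives a finite free $\SS_{\kappa_w}$-algebra $P_w$ with $\pi_0P_w[1/p]\cong K_w\times L_w$. We put $R_p=\prod_wP_w$. If $p$ is unramified in $K$, then $R_p=\prod_w\SS_{\kappa_w}$ and $\OO_p$ is the maximal order.

Since $\OO_p$ is maximal for almost all $p$, there is a unique order $\OO\subset K$ with $\OO\otimes\Z_p=\OO_p$ for every $p$. The rationalization of $\prod_pR_p$ is the discrete ring $K\otimes\Af$. Define
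\[R=K\times_{K\otimes\Af}\textstyle\prod_pR_p.\]
The sequence $0\to\OO\to K\oplus\prod_p\OO_p\to K\otimes\Af\to0$ is exact. So the Mayer--Vietoris sequence shows that $R$ is connective, that $\pi_0R=\OO$, and that
\[\pi_iR=\textstyle\prod_p\pi_iR_p=\OO\otimes\pi_i\SS\qquad\text{for }i>0.\]
A $\Z$-basis of $\OO$ therefore gives an equivalence $\SS^{\oplus n}\simeq R$. This proves (1).
\end{proof}

\begin{example}
For any number field $L$, the algebra $\Q\times L$ satisfies condition (3), since the factor $\Q_p$ can always serve as $K_w$. So every number field is a residue field of the generic fiber of a finite free ring. In particular the absolute Galois group of $\Q$ acts faithfully on the geometric points of the finite covers of $\SS$.
\end{example}

\begin{example}
A Galois extension of $\Q$ which satisfies (3) is unramified at every prime, and so is $\Q$. This excludes all quadratic fields. A cubic field satisfies (3) exactly when no prime is totally ramified in it, because a prime which factors as $\mathfrak{p}^2\mathfrak{q}$ has $K_{\mathfrak{q}}=\Q_p$. For instance $\Q[\theta]/(\theta^3-\theta-1)$, of discriminant $-23$, is the fraction field of $\pi_0R$ for a finite free ring $R$ of rank three.
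\end{example}

\begin{rem}
The order $\pi_0R$ in Theorem \ref{thm:main} is never maximal at a ramified prime $p$. If it were, the ring of integers of a ramified factor $K_v$ would be a direct factor of $\pi_0R\otimes\Z_p$. Theorem \ref{thm:local} would then embed it in the Witt vectors of its residue field, which is impossible. This is why our examples are consistent with \cite{SVW,Dev}: each ramified branch is glued to an unramified one.
\end{rem}

\appendix

\section{Points of finite rational algebras}\label{app}

In this appendix $A$ is a $\Q$-algebra such that $\pi_\ast A$ is finite dimensional, and $\epsilon\colon\pi_0A\to\Q$ is a homomorphism. The letter $\Lambda$ always denotes a discrete ring.

\begin{prop}\label{prop:rational}
Suppose that, for some field $K$, there is a map $A\to K$ inducing $\epsilon$. Then for every reduced $\Q$-algebra $\Lambda$, the space of maps $A\to\Lambda$ inducing $\epsilon$ is nonempty and connected.
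\end{prop}

After passing to a direct factor of $A$, we may assume that $\pi_0A$ is local. Every map from $A$ to a reduced ring then induces $\epsilon$. The proof rests on the following result \cite[Theorem 1.2]{MatR}.

\begin{thm}[Mathew]\label{thm:mathew}
Let $D$ be a rational ring with a unit in degree two, such that $\pi_0D$ is noetherian and $\pi_1D$ is a finitely generated $\pi_0D$-module. For each prime ideal of $\pi_0D$ there is an even periodic $D$-algebra whose $\pi_0$ is the residue field at that prime. It is unique up to equivalence of $D$-algebras.
\end{thm}

\begin{lem}\label{lem:nonzero}
Let $L$ be a field, and let $f,g\colon A\to L$ be ring maps. Then $L\otimes_{g,A\otimes L,f}L\neq0$.
\end{lem}

\begin{proof}
Adjoin an invertible generator $u$ of degree two. The ring $D=(A\otimes L)[u^{\pm1}]$ satisfies the hypotheses of Theorem \ref{thm:mathew}, and $\pi_0D$ is local with residue field $L$. The maps $f$ and $g$ give two $D$-algebra structures on $L[u^{\pm1}]$. By the theorem these $D$-algebras are equivalent. So their tensor product over $D$ maps to $L[u^{\pm1}]$ and is nonzero. This tensor product is $(L\otimes_{g,A\otimes L,f}L)[u^{\pm1}]$.
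\end{proof}

\begin{lem}\label{lem:unique}
Let $f\colon A\to K$ be a map to a field, and let $\Lambda$ be a reduced $K$-algebra. Then every map $g\colon A\to\Lambda$ is homotopic to the composite $A\overset{f}\to K\to\Lambda$.
\end{lem}

\begin{proof}
Put $C=\Lambda\otimes_{g,A\otimes K,f}K$. A homotopy as in the statement is provided by any $\Lambda$-algebra map $C\to\Lambda$. We will show that $C$ is a free $\Lambda$-algebra, so that such a map exists.

First, $\Lambda\to\pi_0C$ is injective. Indeed, a nonzero element of the reduced ring $\Lambda$ becomes a unit in some field $L$, and $L\otimes_\Lambda C\neq0$ by Lemma \ref{lem:nonzero}.

Choose a cofibrant commutative differential graded $K$-algebra representing $A\otimes K$, and represent $f$ and $g$ by strict maps. Let $H$ be its normalized bar construction with respect to $f$. This is a commutative differential graded Hopf algebra under the shuffle product and deconcatenation. The two-sided bar construction which represents $C$ is $\Lambda\otimes_KH$, with a differential twisted by $g$. It is a right $H$-comodule algebra. Filter both objects by bar length. The filtrations are exhaustive and bounded below, so the resulting spectral sequences converge.

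We claim that $E^r(C)=\Lambda\otimes_KE^r(H)$ for all $r$, as algebras and as $E^r(H)$-comodules. This is clear for $r=0$. Suppose it holds for $r$. The difference $\delta=d^r_C-1\otimes d^r_H$ is a $\Lambda$-linear endomorphism of the cofree comodule $\Lambda\otimes_KE^r(H)$. It is therefore determined by its composite with the counit, which is the projection to the filtration zero part $\Lambda$. That composite is the component of $d^r_C$ landing in $\Lambda$. Its image maps to zero in $\pi_0C$, and so vanishes by injectivity. Thus $\delta=0$, and the claim holds for $r+1$.

It follows that $E^\infty(C)=\Lambda\otimes_KE^\infty(H)$. The Hopf algebra $E^\infty(H)$ is graded commutative, and it is connected for the grading by bar length. As $K$ has characteristic zero, it is a free graded commutative algebra \cite[\S7]{MM}. Lift its generators to $\pi_\ast C$. The resulting map from a free $\Lambda$-algebra to $C$ is an isomorphism on associated graded homotopy groups, and so is an equivalence.
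\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
By Lemma \ref{lem:unique}, it is enough to construct a map $A\to\Q$. Call a rational ring $C$ \emph{good} if $\Map(C,\Lambda)$ is nonempty and connected for every reduced $K$-algebra $\Lambda$. By Lemma \ref{lem:unique}, $A$ is good.

Let $C$ be good, and choose a map $C\to K$. The ring $K\otimes_\Q K$ is reduced, so the two composites $C\to K\rightrightarrows K\otimes_\Q K$ are homotopic. Hence $\pi_0C\to K$ has image $\Q$. Let $I$ be the kernel of $\pi_\ast C\to\Q$. By connectedness, $I$ is killed by every map from $C$ to a reduced $K$-algebra.

Form $C'$ from $C$ by attaching $\E_\infty$-cells along all homogeneous elements $z\in I$ of degree different from $-1$. The fibers of $\Map(C',\Lambda)\to\Map(C,\Lambda)$ are products of spaces of nullhomotopies of the images of these elements. Each factor is nonempty, and its set of components is a torsor under $\pi_{|z|+1}\Lambda=0$. So $C'$ is good.

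Iterate this construction, starting from $A$, and let $C_\infty$ be the sequential colimit. A map $A\to K$ extends over each stage, so $C_\infty\neq0$. By construction $\pi_0C_\infty=\Q$, and $\pi_iC_\infty=0$ unless $i=0$ or $i=-1$. Such a ring has a Sullivan model with generators in positive cohomological degrees. Sending the generators to zero gives a map $C_\infty\to\Q$, which we restrict to $A$.
\end{proof}

\end{document}
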